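\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}

\title{Two-sided estimates for $\ell_p\to\ell_q$ norms of inhomogeneous
Rademacher and log-concave random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $1<p,q<\infty$ we determine, up to factors depending only on $p$
and $q$, the expected $\ell_p\to\ell_q$ norm of a matrix of arbitrarily
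weighted independent random signs. For $p=q=2$ this proves the conjecture
of Lata{\l}a and \'Swi\k{a}tkowski. The same formula holds for independent
centered log-concave entries, and for Gaussian entries it gives the
conjecture of Adamczak, Prochno, Strzelecka and Strzelecki. The upper
bound does not require independence. It is obtained by chaining along
well connected sub-matrices, which are counted by revealing their rows
and columns one at a time.
\end{abstract}

\section{Introduction}

The norm of a random matrix with independent, identically distributed
entries is well understood. When the variances vary from entry to entry,
one looks for a formula in which the dimensions do not appear. Two
questions of this kind have received particular attention:\\
-- the spectral norm of a matrix of weighted random signs; and\\
-- the $\ell_p\to\ell_q$ norms of a matrix of weighted Gaussian variables.

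\vspace{2ex}

Let $1<p,q<\infty$, with conjugate exponents $p^*,q^*$. Let $(a_{ij})$ be
an $n\times N$ matrix with non-negative entries, let $\xi=(\xi_{ij})$ be a
random matrix of the same size, and set $X=(a_{ij}\xi_{ij})$. We write
$\|X\|$ for the norm of $X\colon\ell_p^N\to\ell_q^n$. Applying $X$ or its
transpose to a fixed vector leads to the parameters
\[
D_1=\sup_{\|x\|_p\le1}
 \Big(\sum_i\Big(\sum_j a_{ij}^2x_j^2\Big)^{q/2}\Big)^{1/q},
\qquad
D_2=\sup_{\|y\|_{q^*}\le1}
 \Big(\sum_j\Big(\sum_i a_{ij}^2y_i^2\Big)^{p^*/2}\Big)^{1/p^*}.
\]
For $p\le2\le q$ these are the largest $\ell_q$ norm of a column and the
largest $\ell_{p^*}$ norm of a row.

There is a second reason for $\|X\|$ to be large: among $m$ disjoint
blocks, some block will exhibit an event of probability $1/m$. Call rows
and columns \emph{lines}. For a set $I$ of lines and $s\ge1$ define the
weak moment
\[
\sigma_I(s)=\sup_{\|x\|_p\le1,\ \|y\|_{q^*}\le1}
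\Big(\E\Big|\sum_{i,j\notin I}X_{ij}x_jy_i\Big|^s\Big)^{1/s},
\]
and let
\begin{equation}\label{gamma}
\Gamma=\max_{m\ge0}\ \min_{|I|\le m}\ \sigma_I\big(\log(m+3)\big).
\end{equation}

\vspace{2ex}

Consider first the spectral norm, $p=q=2$. For Gaussian entries Bandeira
and van Handel \cite{BvH} found the sharp dimension-dependent bound, and
Lata{\l}a, van Handel and Youssef \cite{LHY} proved that $\E\|X\|$ is of
the order $D_1+D_2+\E\max|X_{ij}|$. For random signs this formula fails.
Seginer \cite{Se} showed that for square matrices $\E\|X\|$ may exceed
$D_1+D_2$ by a factor of order $(\log n)^{1/4}$. Lata{\l}a and
\'Swi\k{a}tkowski \cite{LSw} conjectured that the correct order is
$D_1+D_2+\Gamma$. They proved the lower bound, and the upper bound for
circulant matrices up to a $\log\log n$ factor. Lata{\l}a \cite{La} proved
the upper bound for weights in $\{0,1\}$, and for general weights up to a
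factor $\log\log\log n$.

For other exponents the trace method, on which \cite{BvH,LHY} rely, is
not available. Following Gu\'edon, Hinrichs, Litvak and Prochno
\cite{GHLP}, who treated $p\le2\le q$, Adamczak, Prochno, Strzelecka and
Strzelecki \cite{APSS} conjectured a formula for Gaussian entries and all
$p,q$, and proved it up to logarithms of the dimensions. Lata{\l}a and
Strzelecka \cite{LSt} removed these logarithms in the range
$p\le 2\le q$. These are the strongest results known to us. The subject is
moving quickly, and we claim no priority for special cases that may have
been settled very recently.

Our first theorem treats random signs for all exponents.

\begin{theorem}\label{signs}
Let $\xi_{ij}$ be independent symmetric $\pm1$ variables. For all
$1<p,q<\infty$,
\[
c\,(D_1+D_2+\Gamma)\le\E\|X\|\le C(p,q)\,(D_1+D_2+\Gamma),
\]
where $c>0$ is an absolute constant. If $q<p$, the term $\Gamma$ may be
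omitted.
\end{theorem}

The upper bound uses only two properties of linear forms in $\xi$. Let
$|B|$ and $\|B\|_\infty$ denote the Euclidean norm and the largest modulus
of the entries of a matrix $B$. We assume that for some $K\ge2$ and
$\kappa\in\{0,1\}$, all matrices $B$ and all $s\ge1$,
\begin{align}
\|\la\xi,B\ra\|_s&\le K\big(\sqrt s\,|B|+\kappa s\|B\|_\infty\big),
 \label{H1}\\
\|\la\xi,B\ra\|_{2s}&\le K\|\la\xi,B\ra\|_s. \label{H2}
\end{align}
With an absolute $K$, these hold for independent signs and independent
standard Gaussian variables ($\kappa=0$). They also hold, with $\kappa=1$,
for independent centered log-concave variables of variance one and for
isotropic unconditional log-concave $\xi$.

\begin{theorem}\label{main}
Let $1<p,q<\infty$ and let $\xi$ satisfy \eqref{H1} and \eqref{H2}.\\
i) If $p\le q$ then, with $\beta=\max\{p^*,q\}$,
\[
\E\|X\|\le C_K\big((\sqrt\beta+\kappa\beta)(D_1+D_2)+\Gamma\big).
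\]
ii) If $q<p$ then, with $\beta=\max\{p^*,q\}+pq/(p-q)$,
\[
\E\|X\|\le C_K(\sqrt\beta+\kappa\beta)(D_1+D_2).
\]
iii) If the $\xi_{ij}$ are independent, centered and of variance one, then
\[
\E\|X\|\ge c_K(D_1+D_2+\Gamma).
\]
The positive constants $c_K,C_K$ depend only on $K$.
\end{theorem}

For Gaussian entries the order $\sqrt\beta$ in i) is optimal, and the
theorem yields the conjecture of \cite{APSS} for $1<p,q<\infty$
(Corollary~\ref{gauss}).

\vspace{2ex}

Let us comment on the proof. Its starting point is the method by which
Adamczak, Lata{\l}a, Litvak, Pajor and Tomczak-Jaegermann \cite{ALLPT}
control all sub-matrices of a log-concave random matrix, in a situation
where there are too many supports for a direct union bound. They cut a
test vector into pieces whose Euclidean and supremum norms match the
number of possible pieces, and apply an inequality of the form \eqref{H1}.
In their estimate for order statistics \cite[Section~7.1]{ALLPT}, they
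count tuples of indices one index at a time. An index strongly tied to its
predecessors can take few values, and few indices are weakly tied.

We apply these two ideas to the test matrix $(a_{ij}x_jy_i)$, regarded as
a weighted bipartite graph on the set of lines. In \cite{ALLPT} a tie is
measured by a conditional probability; here it is measured by the
Euclidean norm of the entries joining a line to its predecessors. At the
scale $\tau$, our pieces are the maximal sets $S$ in which every cut has
Euclidean norm at least $\tau$. Passing from one scale to the next changes
the test matrix on $S$ by $O(\tau\sqrt{|S|})$ in the Euclidean norm and by
$O(\tau)$ in each entry. The cut condition also lets us list $S$ so that
most lines are strongly tied to earlier ones. Only the first line is then
expensive to specify, and its cost is accounted for by $\Gamma$.

The decomposition of a graph according to edge connectivity is due to
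Bencz\'ur and Karger \cite{BK}, and the listing is the maximum adjacency
ordering of Nagamochi and Ibaraki \cite{NI}. The counting is also in the
spirit of Kleitman and Winston \cite{KW}. Union bounds over connected sets
were used for norms of random matrices in \cite{BL,La,LSt}.

\vspace{2ex}

Section~\ref{prelim} fixes the notation. Section~\ref{patterns} states the
counting estimate, Theorem~\ref{count}. In Section~\ref{decomp} we
decompose the test matrices. Theorem~\ref{main} is proved in
Section~\ref{uniform}, and applied to the two conjectures in
Section~\ref{appl}. The proof of Theorem~\ref{count} is postponed to
Section~\ref{proofs}.

\section{Notation and preliminaries}\label{prelim}

The letters $c,C,C_0$ denote positive absolute constants, which may change
from line to line. For a random variable $Y$ we write
$\|Y\|_s=(\E|Y|^s)^{1/s}$.

For signs and Gaussian variables, \eqref{H1} and \eqref{H2} are the
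Khintchine and hypercontractive inequalities. For log-concave $\xi$,
\eqref{H2} follows from Borell's lemma \cite{Bo}. Inequality \eqref{H1} is
\cite[Proposition~4.1]{ALLPT} for independent log-concave variables. The
unconditional case reduces to this one by the moment comparison with
independent exponential variables \cite{BN}.

Let $V$ be the set of all $n+N$ lines. We regard an $n\times N$ matrix $B$
as a symmetric function $B_{uv}$ on $V\times V$, vanishing when $u,v$ are
both rows or both columns. In $|B|$ and $\la\xi,B\ra$ each entry is counted
once. For $S\subset V$, the matrix $B[S]$ retains the entries whose row and
column both lie in $S$, and has zeros elsewhere. By $P_S$ we denote the
coordinate projection onto $\R^S$.

A pair $(x,y)$ is identified with a vector $z\in\R^V$, and $\cZ$ is the set
of pairs with $\|x\|_p\le1$ and $\|y\|_{q^*}\le1$. Put
\[
T(z)=(a_{uv}z_uz_v),\qquad Q_v(z)=\Big(\sum_u a_{uv}^2z_u^2\Big)^{1/2},
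\]
so that $\|X\|=\sup_{z\in\cZ}\la\xi,T(z)\ra$. Let $\gamma_v=q$ for a row
and $\gamma_v=p^*$ for a column, and let $\alpha_v=1-1/\gamma_v$. We write
$\beta_0=\max\{p^*,q\}$.

By homogeneity we assume, except in Section~\ref{appl}, that
$\max\{D_1,D_2\}=1$. Then the columns of $(a_{ij})$ have $\ell_q$ norm at
most $1$, its rows have $\ell_{p^*}$ norm at most $1$, and
\begin{equation}\label{total}
\sum_v|z_v|^{1/\alpha_v}\le2,\qquad \sum_vQ_v(z)^{\gamma_v}\le2
\qquad\mbox{for }z\in\cZ.
\end{equation}
Given $z\in\cZ$, let $\mu_v$ be the least integer power of $2$ that is not
smaller than any of $|z_v|^{1/\alpha_v}$, $Q_v(z)^{\gamma_v}$ and $1/|V|$.
Thus
\begin{equation}\label{mass}
|z_v|\le\mu_v^{\alpha_v},\qquad Q_v(z)\le\mu_v^{1-\alpha_v},\qquad
\mu_v\le1,\qquad\sum_v\mu_v\le10.
\end{equation}

Let $f(t)=\min\{1,t^2\}$ and $\tau_k=2^{-k}$. If positive numbers satisfy
$t_{k+1}\ge2t_k$, then $\sum_k\min\{t_k,1/t_k\}\le4$. In particular,
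\begin{equation}\label{geom}
\sum_k\tau_kf(b/\tau_k)\le4b\qquad\mbox{for }b\ge0.
\end{equation}

\begin{lemma}\label{union}
Let $(Y_\pi)$ be a countable family of random variables with finite
moments, and let $c_\pi\ge2$ satisfy $\sum_\pi e^{-c_\pi}\le C_0$. There is
a random variable $W$ with $\E W\le e(1+C_0)$ such that, almost surely,
$|Y_\pi|\le W\|Y_\pi\|_{c_\pi}$ for all $\pi$.
\end{lemma}

\begin{proof}
Let $W=\sup_\pi|Y_\pi|/\|Y_\pi\|_{c_\pi}$, with $0/0=0$. By Markov's
inequality, $\PP(W>et)\le\sum_\pi(et)^{-c_\pi}\le C_0t^{-2}$ for $t\ge1$.
\end{proof}

\begin{defi}
Let $\theta>0$. A set $S\subset V$ with $|S|\ge2$ is
\emph{$\theta$-connected} for a matrix $B$ if
\[
\sum_{u\in S',\ v\in S\setminus S'}B_{uv}^2\ge\theta^2
\qquad\mbox{whenever }\emptyset\ne S'\subsetneq S.
\]
The maximal $\theta$-connected sets are the \emph{$\theta$-components} of
$B$.
\end{defi}

If two $\theta$-connected sets intersect, every cut of their union cuts
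one of them. So the union is $\theta$-connected, and distinct components
are disjoint. The next fact goes back to \cite{BK}.

\begin{lemma}\label{rest}
Let $B=B[U]$ and $B'=B-\sum_SB[S]$, where $S$ runs over the
$\theta$-components of $B$. Then $|B'|\le\theta\sqrt{|U|}$ and
$\|B'\|_\infty\le\theta$.
\end{lemma}

\begin{proof}
Start with the partition $\{U\}$. As long as some part is neither a
singleton nor $\theta$-connected, split it along a cut on which the sum of
squared entries is less than $\theta^2$. There are fewer than $|U|$ splits.
Each final part is a singleton or lies in a component, so every non-zero
entry of $B'$ belongs to one of the cuts used.
\end{proof}

\section{New bounds for the number of connected sets}\label{patterns}

We shall count sets of lines together with approximate values of a test
vector on them.

\begin{defi}
A \emph{pattern} $\pi$ consists of a scale $\rho$, which is an integer
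power of $2$, a support $U\subset V$, and for each $v\in U$ a label
$(d_v,g_v)$, which is a pair of integers with $d_v\ge0$ and
$|g_v|\le2^{d_v}$.
\end{defi}

With a pattern we associate the vector $\zeta^\pi$, equal to
$g_v2^{-d_v/\gamma_v}$ at $v\in U$ and to zero elsewhere, and the matrix
$T_\pi=\rho T(\zeta^\pi)$. Note that $|\zeta^\pi_v|\le2^{d_v}$. The pattern
is \emph{connected} if $U$ is $1$-connected for $T_\pi$. It is
\emph{solid} if $U$ is a union, possibly empty, of $1$-components of
$T_\pi$. Its complexity is measured by
\[
L(\pi)=\sum_{v\in U}(d_v+1),\qquad
\Phi(\pi)=\sum_{v\in V}f\big((\rho Q_v(\zeta^\pi))^{\gamma_v}\big).
\]
The second quantity is a smoothed count of the lines of the whole matrix
that are strongly tied to $\pi$.

Suppose that $S$ is $1$-connected for $T_\pi$. Cutting off one line shows
that some entry of $T_\pi[S]$ has modulus at least
$|S|^{-1/2}\ge2^{-|S|}$. Hence
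\begin{equation}\label{bigentry}
\max_{u,v\in S}\rho\,a_{uv}\ge2^{-\sum_{v\in S}(d_v+1)}.
\end{equation}

The following theorem is our main technical tool. Its proof is in
Section~\ref{proofs}.

\begin{theorem}\label{count}
Fix a scale $\rho$.\\
i) For every $v_0\in V$,
\[
\sum_\pi\exp\big(-5\beta_0L(\pi)-\Phi(\pi)\big)\le1,
\]
where $\pi$ runs over the connected patterns of scale $\rho$ whose support
contains $v_0$.\\
ii) Let $r>0$, and let $w_v\ge0$ satisfy $a_{uv}\le\max\{w_u,w_v\}$ for all
$u,v$. Then
\[
\sum_\pi\exp\big(-5(\beta_0+r)L(\pi)-\Phi(\pi)\big)
\le\exp\Big(\sum_{v\in V}f\big((\rho w_v)^r\big)\Big),
\]
where $\pi$ runs over the solid patterns of scale $\rho$.
\end{theorem}

\section{Estimates for increments of test matrices}\label{decomp}

Fix $z\in\cZ$, with $\mu_v$ as in \eqref{mass}. Let $[t]$ denote $t$
rounded towards zero to an integer. For $k\ge-1$ put
\[
d_v(k)=k+\log_2\mu_v,\qquad
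g_v(k)=\big[2^{d_v(k)}z_v\mu_v^{-\alpha_v}\big],
\]
\[
z^k_v=\mu_v^{\alpha_v}2^{-d_v(k)}g_v(k)
=\tau_k^{\alpha_v}g_v(k)2^{-d_v(k)/\gamma_v}.
\]
We have $|g_v(k)|\le2^{d_v(k)}$. So $z_v^k=0$ if $d_v(k)<0$, and in
particular $z^{-1}=0$. Also $g_v(k-1)=[g_v(k)/2]$. As $k$ grows, $z_v^k$
moves monotonically from $0$ to $z_v$, and by \eqref{mass},
\begin{equation}\label{round}
|z_v-z_v^k|\,Q_v(z)\le\mu_v2^{-d_v(k)}=\tau_k.
\end{equation}

Set
\[
\delta=\frac1p-\frac1q,\qquad\rho_k=2^{-\lceil k\delta\rceil},\qquad
\theta_k=\tau_k^{1+\delta}/\rho_k.
\]
Then $\rho_k\le\tau_k^\delta$ and $\tau_k\le\theta_k<2\tau_k$, so that
$\theta_k$ decreases. Since $|\delta|<1$, the ratio $\rho_{k-1}/\rho_k$
belongs to $\{1/2,1,2\}$.

Let $\cS_k$ be the family of $\theta_k$-components of $T(z^k)$, let $U_k$
be their union, and let
\[
M_k=\sum_{S\in\cS_k}T(z^k)[S].
\]
By monotonicity, each member of $\cS_{k-1}$ is contained in a member of
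$\cS_k$. Moreover $\cS_{-1}=\emptyset$, and $M_k\to T(z)$ by
Lemma~\ref{rest}.

Let $k\ge0$ and let $U$ be a union of members of $\cS_k$. Every $v\in U$
has $z_v^k\ne0$, hence $d_v(k)\ge0$. We may therefore define
$\pi=\pi(k,U)$ as the pattern with scale $\rho_k$, support $U$ and labels
$(d_v(k),g_v(k))$. For a row $u$ and a column $v$ we have
$\alpha_u+\alpha_v=1+\delta$. Consequently
\begin{equation}\label{scaling}
T(z^k)[U]=\theta_kT_\pi,\qquad
\big(\rho_kQ_v(\zeta^\pi)\big)^{\gamma_v}\le Q_v(P_Uz)^{\gamma_v}/\tau_k
\quad(v\in V).
\end{equation}
Thus $\pi(k,U)$ is solid, and it is connected if $U\in\cS_k$. Finally, put
\[
\Delta(k,U)=(M_k-M_{k-1})[U].
\]

\begin{prop}\label{incr}
To each pattern $\pi$ one can assign a set $\cD(\pi)$ of at most three
matrices, not depending on $z$ or $k$, such that always
$\Delta(k,U)/\theta_k\in\cD(\pi(k,U))$, and every $B\in\cD(\pi)$ satisfies
\[
|B|\le8\sqrt{L(\pi)},\qquad\|B\|_\infty\le8.
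\]
\end{prop}

\begin{proof}
Let $\cD(\pi)$ consist of all matrices $\Delta(k,U)/\theta_k$ arising from
some $z,k,U$ with $\pi(k,U)=\pi$. The matrix $M_k[U]/\theta_k$ is the sum
of the restrictions of $T_\pi$ to its $1$-components, so it is determined
by $\pi$. Let $\zeta'_v=[g_v/2]2^{-(d_v-1)/\gamma_v}$ on $U$, and
$\zeta'_v=0$ elsewhere. Then
\[
T(z^{k-1})[U]/\theta_k=2^{1+\delta}\rho_kT(\zeta'),\qquad
\theta_{k-1}/\theta_k=2^{1+\delta}\rho_k/\rho_{k-1}.
\]
Each member of $\cS_{k-1}$ is contained in $U$ or disjoint from it, and
those contained in $U$ are the $\theta_{k-1}$-components of
$T(z^{k-1})[U]$. So $M_{k-1}[U]/\theta_k$ is determined by $\pi$ and
$\rho_{k-1}/\rho_k$. This gives $|\cD(\pi)|\le3$.

For $S\in\cS_k$ write
\[
\Delta(k,S)=\big(T(z^k)-T(z^{k-1})\big)[S]
+\big(T(z^{k-1})-M_{k-1}\big)[S].
\]
The entry of the first summand in row $i$ and column $j$ has modulus at
most
\[
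a_{ij}|z_i-z_i^{k-1}||z_j|+a_{ij}|z_i||z_j-z_j^{k-1}|.
\]
By \eqref{round}, the first terms form a matrix whose rows have Euclidean
norm at most $2\tau_k$, and the second terms form a matrix with the same
bound for columns. Hence the first summand has Euclidean norm at most
$4\tau_k\sqrt{|S|}$ and entries bounded by $4\tau_k$. The second summand
obeys the same bounds, by Lemma~\ref{rest} and $\theta_{k-1}<4\tau_k$.
Finally, $\Delta(k,U)$ is the sum of the disjointly supported matrices
$\Delta(k,S)$ with $S\subset U$, while $|U|\le L(\pi)$ and
$\tau_k\le\theta_k$.
\end{proof}

Together with \eqref{H1}, the proposition gives for $B\in\cD(\pi)$,
$\beta\ge1$ and $H\ge L(\pi)$,
\begin{equation}\label{moment}
\|\la\xi,B\ra\|_s\le CK(\sqrt\beta+\kappa\beta)H
\qquad\mbox{whenever }1\le s\le12\beta H.
\end{equation}
We next sum the complexities over all scales.

\begin{prop}\label{budget}
For every $z\in\cZ$,
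\begin{equation}\label{bud1}
\sum_{k\ge0}\tau_k\,(L+\Phi)(\pi(k,U_k))\le48.
\end{equation}
If $p\le q$, then also
\begin{equation}\label{bud2}
\sum_{k\ge0}\tau_k\sum_{S\in\cS_k}(L+\Phi)(\pi(k,S))\le48.
\end{equation}
\end{prop}

\begin{proof}
Since $\tau_k=\mu_v2^{-d_v(k)}$, the contribution of $L$ to either sum is
at most
\[
\sum_v\mu_v\sum_{d\ge0}(d+1)2^{-d}\le40.
\]
The contribution of $\Phi$ to \eqref{bud1} is at most
$4\sum_vQ_v(z)^{\gamma_v}\le8$, by \eqref{scaling}, \eqref{geom} and
\eqref{total}.

For \eqref{bud2}, fix $v\in V$ and put $\gamma=\gamma_v$,
$b=\min\{\gamma,2\}$ and
\[
\nu_v(S)=\sum_{u\in S}|a_{uv}z_u|^b,\qquad
t_{k,S}=\nu_v(S)^{\gamma/b}/\tau_k.
\]
As $Q_v(P_Sz)\le\nu_v(S)^{1/b}$, the line $v$ contributes to
$\tau_k\Phi(\pi(k,S))$ at most $\tau_kf(t_{k,S})$. This vanishes if
$\nu_v(S)=0$, and otherwise
\[
\tau_kf(t_{k,S})\le
\nu_v(V)^{\gamma/b-1}\,\nu_v(S)\min\{t_{k,S},1/t_{k,S}\}.
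\]
Expand $\nu_v(S)$ as a sum over $u\in S$. The components containing a fixed
$u$ increase with $k$, so along them $t_{k,S}$ at least doubles at each
step. The total contribution of $v$ is therefore at most
$4\nu_v(V)^{\gamma/b}$.

Now sum $\nu_v(V)^{\gamma/b}$ over the rows. If $q\ge2$ we obtain
$\sum_iQ_i(z)^q\le1$. If $q<2$ we obtain
\[
\sum_j|x_j|^q\sum_ia_{ij}^q\le\|x\|_q^q\le1,
\]
because $p\le q$. The columns are handled in the same way, using
$q^*\le p^*$.
\end{proof}

\section{Uniform bounds for bilinear forms}\label{uniform}

In this section we prove Theorem~\ref{main}. With $\beta$ as in the
relevant part of that theorem, write $\Lambda=\sqrt\beta+\kappa\beta$. For
$p\le q$ we estimate each component separately. For $q<p$ we treat all
components of one scale together.

\subsection{Step I: $p\le q$}

Let $m_{-1}=0$ and $m_h=2^{2^h}$ for $h\ge0$. By \eqref{gamma} there are
sets $I_h\subset V$, $h\ge-1$, such that
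\[
|I_h|\le m_h,\qquad\sigma_{I_h}(\log(m_h+3))\le\Gamma.
\]
We take $I_h=V$ once $m_h\ge|V|$.

Let $\Pi$ be the family of connected patterns of scale at most $1$. As
$\delta\ge0$, it contains every $\pi(k,S)$ with $S\in\cS_k$. For
$\pi\in\Pi$, let $h(\pi)$ be the least $h\ge0$ such that the support of
$\pi$ meets $I_h$, and set
\[
c_\pi=2^{h(\pi)+1}+6\beta L(\pi)+\Phi(\pi).
\]
By \eqref{bigentry} and $a_{uv}\le1$, a pattern $\pi\in\Pi$ of scale $\rho$
satisfies $e^{-L(\pi)}\le\rho$. Applying Theorem~\ref{count} i) to each
scale and each $v_0\in I_h$, we get
\[
\sum_{\pi\in\Pi}e^{-c_\pi}\le
\sum_{h\ge0}m_he^{-2^{h+1}}\sum_{\rho\le1}\rho\le C.
\]
Lemma~\ref{union} provides $W$ with $\E W\le C$ such that, almost surely,
\begin{equation}\label{event}
|\la\xi,B\ra|\le W\|\la\xi,B\ra\|_{c_\pi}
\qquad\mbox{for all }\pi\in\Pi,\ B\in\cD(\pi)\cup\{T_\pi\}.
\end{equation}

Fix $z=(x,y)\in\cZ$. Let $S\in\cS_k$, $\pi=\pi(k,S)$ and $h=h(\pi)$. Call
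the pair $(k,S)$ \emph{small} if $6\beta L(\pi)+\Phi(\pi)\le2^{h+1}$, and
\emph{large} otherwise.

For a small pair, $c_\pi\le2^{h+2}\le16\log(m_{h-1}+3)$. The set $S$ is
disjoint from $I_{h-1}$. So \eqref{event}, \eqref{scaling} and four
applications of \eqref{H2} give
\begin{equation}\label{small}
|\la\xi,M_k[S]\ra|\le WK^4\Gamma\,\|P_Sx\|_p\|P_Sy\|_{q^*}.
\end{equation}
For a large pair, $c_\pi\le12\beta(L+\Phi)(\pi)$. So \eqref{event} and
\eqref{moment} give
\begin{equation}\label{large}
|\la\xi,\Delta(k,S)\ra|\le CWK\Lambda\,\tau_k(L+\Phi)(\pi).
\end{equation}

Fix $l\ge0$ and start from $M_l=\sum_{S\in\cS_l}M_l[S]$. Whenever a term
$M_k[S]$ with $(k,S)$ large occurs, replace it using the identity
\[
M_k[S]=\Delta(k,S)+\sum_{S'\in\cS_{k-1},\ S'\subset S}M_{k-1}[S'].
\]
The procedure ends, since $\cS_{-1}=\emptyset$. It expresses $M_l$ as a sum
of increments $\Delta(k,S)$ over distinct large pairs and of matrices
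$M_k[S]$ over small pairs. The sets $S$ in these small pairs are pairwise
disjoint. For them, H\"older's inequality and $p\le q$ yield
\[
\sum_S\|P_Sx\|_p\|P_Sy\|_{q^*}\le
\Big(\sum_S\|P_Sx\|_p^q\Big)^{1/q}\|y\|_{q^*}\le1.
\]
By \eqref{small}, \eqref{large} and \eqref{bud2},
\[
|\la\xi,M_l\ra|\le W(K^4\Gamma+CK\Lambda).
\]
Let $l\to\infty$, take the supremum over $z$, and then the expectation.
This proves part i).

\subsection{Step II: $q<p$}

Let $r=pq/(p-q)$, so that $\delta=-1/r$ and $\beta=\beta_0+r$. Choose a
largest entry of $(a_{ij})$, give its value as the weight $w_v$ to both its
row and its column, and delete these two lines. Repeat until no rows or no
columns remain, and give the remaining lines weight zero. Looking at the
first moment when $u$ or $v$ is deleted, we see that
$a_{uv}\le\max\{w_u,w_v\}$.

The chosen entries $b_1,b_2,\ldots$ lie in distinct rows and distinct
columns. Hence
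\[
\|(b_l)\|_r=\sup_{\|x\|_p\le1}\|(b_lx_l)\|_q\le D_1\le1,
\]
and $\sum_vw_v^r\le2$. Put $\varphi_k=\sum_vf((\rho_kw_v)^r)$. Since
$\rho_k^r\le1/\tau_k$, inequality \eqref{geom} gives
\begin{equation}\label{seeds}
\sum_{k\ge0}\tau_k\varphi_k\le8.
\end{equation}

For $k\ge0$ and a solid pattern $\pi$ of scale $\rho_k$, set
\[
c_{k,\pi}=5\beta L(\pi)+\Phi(\pi)+\varphi_k+k+2.
\]
By Theorem~\ref{count} ii), $\sum_{k,\pi}e^{-c_{k,\pi}}\le1$. So there is
$W$ with $\E W\le C$ such that, almost surely,
$|\la\xi,B\ra|\le W\|\la\xi,B\ra\|_{c_{k,\pi}}$ for all these pairs
$(k,\pi)$ and all $B\in\cD(\pi)$.

For every $z\in\cZ$ we have $T(z)=\sum_{k\ge0}\Delta(k,U_k)$. By
\eqref{moment}, \eqref{bud1} and \eqref{seeds},
\[
|\la\xi,T(z)\ra|\le CWK\Lambda\sum_{k\ge0}\tau_k
\big((L+\Phi)(\pi(k,U_k))+\varphi_k+k+2\big)\le CWK\Lambda.
\]
This proves part ii).

\subsection{Conclusion of the proof of Theorem \ref{main}}

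It remains to prove the lower bound iii), which for $p=q=2$ goes back to
\cite{LSw}. By \eqref{H2} with $s=1$ we have
$\E|(Xx)_i|\ge K^{-1}(\sum_ja_{ij}^2x_j^2)^{1/2}$. Jensen's inequality
gives $\E\|X\|\ge D_1/K$, and the same holds for $D_2$. In our
normalization,
\begin{equation}\label{lowD}
\E\|X\|\ge1/K.
\end{equation}

Fix $m\ge0$, and let $s=\log(m+3)$ and $b=\min_{|I|\le m}\sigma_I(s)$.
Given $I$ with $|I|\le m$, choose $z\in\cZ$ vanishing on $I$ with
$\|\la\xi,T(z)\ra\|_s\ge b$. The set $J=\{v\notin I:\mu_v\ge s^{-2}\}$ has
at most $10s^2$ elements. By \eqref{mass}, the line $v$ of $T(z)$ has
Euclidean norm at most $\mu_v$, so
\[
|T(z)-T(z)[J]|^2\le\sum_{v:\ \mu_v<s^{-2}}\mu_v^2\le10s^{-2}.
\]
By \eqref{H1}, the variable $Y=\la\xi,T(z)[J]\ra$ satisfies
$\|Y\|_s\ge b-7K$. Clearly $|Y|\le\|X\|$.

Repeat the construction, each time taking for $I$ the union of the sets $J$
already obtained. This can be done
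$\lfloor m/(10s^2)\rfloor+1\ge ce^{s/2}$ times. The resulting variables $Y$
are independent, since the sets $J$ are disjoint. Let
$u=\max\{1,s/(4\log K)\}$. By \eqref{H2} and the Paley--Zygmund inequality,
each of them satisfies $\|Y\|_u\ge c_K\|Y\|_s$ and
\[
\PP\big(|Y|\ge\|Y\|_u/2\big)\ge(1-2^{-u})^2K^{-2u}\ge(2K)^{-2}e^{-s/2}.
\]
With probability at least $c_K$, one of these events occurs. Hence
$\E\|X\|\ge c_K(b-7K)$. Taking the maximum over $m$ and using \eqref{lowD}
finishes the proof. \qed

\section{Random signs and Gaussian matrices}\label{appl}

Theorem~\ref{signs} is the case of Theorem~\ref{main} in which
$\xi_{ij}=\eps_{ij}$ are independent signs. For the spectral norm we
restate it in the form conjectured in \cite{LSw}. Write
${\rm Log}\,m=\max\{1,\log m\}$.

\begin{cor}
For $n=N$ and $p=q=2$, the expectation $\E\|(a_{ij}\eps_{ij})\|$ is
comparable, with absolute constants, to
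\[
\max_i\Big(\sum_ja_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_ia_{ij}^2\Big)^{1/2}
+\Gamma',
\]
where
\[
\Gamma'=\max_{1\le m\le n}\ \min_{J\subset\{1,\ldots,n\},\,|J|\le m}\
\sup_{\|x\|_2,\|y\|_2\le1}
\Big\|\sum_{i,j\notin J}a_{ij}\eps_{ij}x_jy_i\Big\|_{{\rm Log}\,m}.
\]
\end{cor}

\begin{proof}
Any $m$ lines have at most $m$ distinct indices, and $\sigma_I$ decreases
as $I$ grows. So $\Gamma'\le\Gamma$. Conversely, for $2\le m\le2n$, a set
$J$ of at most $\lfloor m/2\rfloor$ indices removes at most $m$ lines, and
$\log(m+3)\le C\,{\rm Log}\lfloor m/2\rfloor$. The terms of \eqref{gamma}
with $m>2n$ vanish, and those with $m\le1$ are at most
$\sigma_\emptyset(2)\le D_1$. By \eqref{H2}, $\Gamma\le C\Gamma'+D_1$.
\end{proof}

For Gaussian entries we obtain the formula conjectured in \cite{APSS}. Its
first case is the theorem of \cite{LSt}.

\begin{cor}\label{gauss}
Let $\xi_{ij}$ and $G_l$ be independent standard Gaussian variables, and
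let $1<p,q<\infty$. Up to factors depending only on $p$ and $q$, $\E\|X\|$
equals
\[
D_1+D_2+
\begin{cases}
\E\max_{i,j}|X_{ij}|&\mbox{if }p\le2\le q,\\
\E\max_j\|(a_{ij})_i\|_{2q/(2-q)}|G_j|&\mbox{if }p\le q<2,\\
\E\max_i\|(a_{ij})_j\|_{2p/(p-2)}|G_i|&\mbox{if }2<p\le q,\\
0&\mbox{if }q<p.
\end{cases}
\]
\end{cor}

\begin{proof}
The last case is contained in Theorem~\ref{main}, and the third follows
from the second by transposition. For the other two we use
$\|\la\xi,T(z)\ra\|_s\le\sqrt s\,|T(z)|$ and the standard bound
\begin{equation}\label{gmax}
\sqrt{\log(m+3)}\;b^*_{m+1}\le C\,\E\max_lb_l|G_l|,
\end{equation}
where $(b^*_l)$ is the non-increasing rearrangement of a non-negative
sequence $(b_l)$.

If $p\le2\le q$ and $z\in\cZ$ vanishes on $I$, then
$|T(z)|\le\max_{i,j\notin I}a_{ij}$. Take for $I$ the rows of the $m$
largest entries. By \eqref{gmax}, $\Gamma\le C\E\max|X_{ij}|$. Also
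$\max|X_{ij}|\le\|X\|$.

If $p\le q<2$, put
\[
b_j=\|(a_{ij})_i\|_{2q/(2-q)}
=\max_{\|y\|_{q^*}\le1}\Big(\sum_ia_{ij}^2y_i^2\Big)^{1/2}.
\]
Then $|T(z)|\le\max_{j\notin I}b_j$ for $z\in\cZ$ vanishing on $I$.
Removing the $m$ columns with the largest $b_j$ gives
$\Gamma\le C\E\max_jb_j|G_j|$. Testing each column against its own
maximizer $y$ shows that $\E\max_jb_j|G_j|\le\E\|X\|$.
\end{proof}

\noindent{\bf Remark.} Let $p=2\le q$ and let $X$ be a single column of $n$
standard Gaussian variables. Then $D_1=n^{1/q}$, $D_2=1$ and $\Gamma\le C$,
while $\E\|X\|\ge c\sqrt q\,n^{1/q}$ for large $n$. Thus the order
$\sqrt\beta$ in Theorem~\ref{main} i) cannot be lowered.

\section{Proofs of results from Section \ref{patterns}}\label{proofs}

\subsection{Ordering a connected set}

We first show that, in a suitable order, few lines are weakly tied to their
predecessors. Write $\log_+t=\max\{0,\log t\}$.

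\begin{lemma}\label{order}
Let $S$ be $1$-connected for $B$. Starting from any $v_1\in S$, one can
list $S$ as $v_1,\ldots,v_{|S|}$ so that the numbers
$b_l=\sum_{l'<l}B_{v_{l'}v_l}^2$, $l\ge2$, are positive and
\[
\sum_{l\ge2}\log_+(1/b_l)\le2|S|.
\]
\end{lemma}

\begin{proof}
At each step choose $v_l$ among the remaining lines so as to maximize
$b_l$. Then $b_l>0$, because $S$ is $1$-connected.

Fix $t\in(0,1)$, let $n(t)$ be the number of $l\ge2$ with $b_l<t$, and
suppose that $n(t)\ge1$. Cutting the list just before each such $l$
produces $n(t)+1$ blocks. If $v$ lies in a block starting at $v_l$ with
$l\ge2$, the choice of $v_l$ gives
\[
\sum_{l'<l}B_{v_{l'}v}^2\le b_l<t.
\]
So the sum of the squared entries joining distinct blocks is at most
$t|S|$. On the other hand, the squared entries joining one block to the
rest of $S$ sum to at least $1$, and each entry is counted in this way for
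at most two blocks. Therefore $n(t)\le2t|S|$, which is also true when
$n(t)=0$. It follows that
\[
\sum_{l\ge2}\log_+(1/b_l)=\int_0^1n(t)\,\frac{dt}t\le2|S|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{count}}

We construct a random pattern of scale $\rho$, and bound from below the
probability that it equals a given one. In case i) let $\phi_v=0$ for all
$v$, and start with the support $\{v_0\}$. In case ii) let
$\phi_v=f((\rho w_v)^r)$, and start with the empty support. For
$\zeta\in\R^V$ put
\[
F_v(\zeta)=\max\big\{\phi_v,\ f\big((\rho Q_v(\zeta))^{\gamma_v}\big)\big\}
\in[0,1].
\]

Give each $v\in V$ a threshold $\omega_v$, uniform on $(0,2)$, and a label,
equal to $(d,g)$ with probability
\[
\lambda(d,g)=2^{-d-1}(2^{d+1}+1)^{-1}\ge2e^{-3(d+1)}
\qquad(d\ge0,\ |g|\le2^d).
\]
All these variables are independent. Let $\zeta$ be the vector of the
current pattern. As long as some line $v$ outside the support has
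$\omega_v\le F_v(\zeta)$, add the first such line, with its label. Denote
the final pattern by $\hat\pi$. Adding a line never decreases any $F_v$.

Now fix a pattern $\pi$ from the sum to be estimated, with support $U$.
List the $1$-components of $T_\pi$ one after another, ordering each by
Lemma~\ref{order}. In case i) there is one component, and we start it at
$v_0$. In case ii), by \eqref{bigentry} and the assumption on $w$, we can
start each component $S$ at a line $v$ satisfying
\begin{equation}\label{first}
\log(1/\phi_v)\le2r\sum_{u\in S}(d_u+1).
\end{equation}
For $v\in U$, let $\zeta^{<v}$ be the restriction of $\zeta^\pi$ to the
lines preceding $v$ in the list. Consider the event on which\\
-- the labels on $U$ are those of $\pi$;\\
-- $\omega_v\le F_v(\zeta^{<v})$ for all $v\in U$ outside the initial
support; and\\
-- $\omega_v>F_v(\zeta^\pi)$ for all $v\notin U$.\\
On this event $\hat\pi=\pi$. Indeed, by monotonicity no line outside $U$ is
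ever added, while the earliest line of the list not yet added is always
eligible.

Suppose that $v$ is not the first line of its component, and let $b$ be its
number from Lemma~\ref{order}. Then
$b\le\rho^2(\zeta_v^\pi)^2Q_v(\zeta^{<v})^2$, so
$\rho Q_v(\zeta^{<v})\ge2^{-d_v}\sqrt b$. As $\gamma_v\le\beta_0$,
\[
\log\big(1/F_v(\zeta^{<v})\big)\le\beta_0\log_+(1/b)+2\beta_0d_v.
\]
By Lemma~\ref{order}, these terms sum to at most $2\beta_0L(\pi)$. In case
ii), the first lines of the components add at most $2rL(\pi)$, by
\eqref{first}. The probabilities of the labels, together with the factors
$1/2$ from the thresholds on $U$, have product at least $e^{-3L(\pi)}$.
Finally, since $1-t/2\ge e^{-t}$ on $[0,1]$,
\[
\prod_{v\notin U}\big(1-F_v(\zeta^\pi)/2\big)
\ge\exp\Big(-\Phi(\pi)-\sum_v\phi_v\Big).
\]
Setting $r=0$ in case i), we obtain in both cases
\[
\PP(\hat\pi=\pi)\ge
\exp\Big(-(3+2\beta_0+2r)L(\pi)-\Phi(\pi)-\sum_v\phi_v\Big).
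\]
These probabilities sum to at most $1$, and
$3+2\beta_0+2r\le5(\beta_0+r)$. Both parts of the theorem follow. \qed

\end{document}
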